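\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}

\title{Lyndon words and the girth of free nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An element of a free group lies in the $n$th term of the lower central series if and only if every Lyndon word of length less than $n$ has coefficient zero in its Magnus expansion. Let $\alpha(n)$ be the least length of a nontrivial element with this property. A Fibonacci construction shows that $\alpha(n)=O(n^{\log_\phi 2})$, where $\phi$ is the golden ratio, while the known lower bound is $n$. We prove that $\alpha(n)\geq c\,n\log n/(\log\log n)^2$ for an absolute constant $c>0$ and all large $n$. Thus the girth of a free nilpotent group is superlinear in its class. We also show that such an element has length at least $(n/3)^{1+c/\log K}$ if its reduced word contains no $K$th power, even when the coefficients are only required to vanish modulo~$2$.
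\end{abstract}

\noindent\textbf{Keywords:} Lyndon word, Lower central series, Magnus expansion, Girth, Golden ratio, Periodicity

\section{Introduction}

Chen, Fox, and Lyndon~\cite{CFL} used Lyndon words to describe the lower central series $\gamma_1=F$, $\gamma_{n+1}=[\gamma_n,F]$ of a free group $F$. The \emph{depth} of an element $w\neq1$, that is, the largest $n$ with $w\in\gamma_n$, is the length of the shortest Lyndon word that has a nonzero coefficient in the Magnus expansion of $w$. The corresponding commutators are built by multiplying Lyndon words in pairs, so it matters how fast this process can grow. Saari~\cite{Saari} answered this for words: a Lyndon word of length $n$ has at least $\lceil\log_\phi n\rceil+1$ distinct Lyndon factors, where $\phi=(1+\sqrt5)/2$, and the Fibonacci Lyndon words attain the bound; see also~\cite{GSS}. The base $2$ would require repeated doubling, and a square is not a Lyndon word.

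In the group itself, the extremal problem is to determine
\[
\alpha(n)=\min\{\,|w| : w\in\gamma_n,\ w\neq1\,\},
\]
the girth of the free nilpotent group $F/\gamma_n$ with respect to its standard generators. Fox's free differential calculus~\cite{Fox} gives a linear lower bound, which Malestein and Putman~\cite{MP} put in the form $\alpha(n)\geq n$. Iterated commutators give $\alpha(n)=O(n^2)$. Elkasapy and Thom~\cite{ET} lowered the exponent to $1.4412$, and Elkasapy~\cite{Elkasapy} lowered it to $\log_\phi2=1.4404\ldots$ by constructing words whose lengths double while their depths follow the Fibonacci recursion. These words are the source of the exponent in Kuperberg's version of the Solovay--Kitaev algorithm~\cite{Kuperberg}. To our knowledge, it has remained open whether $\alpha(n)/n$ is unbounded.

We settle this question. Theorem~\ref{thm:main} states that a nontrivial element of length $L$ has depth $O(L(\log\log L)^2/\log L)$, and hence
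\[
\alpha(n)\geq c\,\frac{n\log n}{(\log\log n)^2}
\]
for all large $n$ (Corollary~\ref{cor:girth}). For words that contain no $K$th power, Theorem~\ref{thm:powerfree} gives the stronger bound $3L^{1-c/\log K}$ on the depth. All constants are independent of the rank of $F$. We do not reach the exponent $\log_\phi2$, and the problem of whether the Fibonacci construction is optimal stays open.

The proof rests on the same principle as Saari's theorem, namely that doubling can be sustained only by squares. Modulo~$2$ the linear bound is sharp, as the words $a^{2^e}$ show. We recover it by a procedure that repeatedly halves a set of letters of the word, and we show in Lemma~\ref{lem:gain} that the procedure saves a constant factor unless the word is a proper power. This saving can be compounded away from long periodic factors. Long periodic factors, in turn, contribute little to the depth in characteristic zero, and Lemma~\ref{lem:glue} allows us to combine the two estimates.

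The integration of edge functions used below is a form of Fox's calculus~\cite{Fox}. The use of random polynomials over $\FF_2$ in Lemma~\ref{lem:free} is the device of Razborov~\cite{Razborov}.

\section{Preliminaries}

For the standard terminology of words we refer to~\cite{Lothaire}. Let $F$ be the free group on a finite ordered alphabet $\calA$ with at least two letters. We identify an element $g$ with its reduced word over $\calA\cup\calA^{-1}$, and we write $|g|$ for its length and $\#X$ for the cardinality of a set $X$.

The \emph{Magnus expansion} is the homomorphism from $F$ to the units of the ring of noncommutative integer power series given by $a\mapsto1+X_a$. For $u=a_1\cdots a_d\in\calA^*$, let $\binom gu$ be the coefficient of $X_{a_1}\cdots X_{a_d}$ in the expansion of $g$. Put
\[
\nu(g)=\min\Bigl\{|u|\geq1:\tbinom gu\neq0\Bigr\},\qquad
\nu_2(g)=\min\Bigl\{|u|\geq1:\tbinom gu\text{ is odd}\Bigr\},
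\]
with $\nu(1)=\nu_2(1)=\infty$. For every $d$, the elements with $\nu_2(g)\geq d$ form a normal subgroup.

\begin{lemma}[Magnus~\cite{Magnus}; Chen, Fox, and Lyndon~\cite{CFL}]\label{lem:cfl}
The following hold.
\begin{enumerate}
\item[(i)] We have $g\in\gamma_n$ if and only if $\nu(g)\geq n$.
\item[(ii)] If $g\neq1$, then $\binom gu\neq0$ for some Lyndon word $u$ of length $\nu(g)$.
\item[(iii)] As a function of $g$, the product $\binom gu\binom gv$ is an integer linear combination of the functions $\binom gx$ with $|x|\leq|u|+|v|$.
\end{enumerate}
\end{lemma}

The next lemma, which contains the linear bound, is well known.

\begin{lemma}\label{lem:linear}
If $g\neq1$ and $j\geq1$, then $\nu(g)\leq\nu_2(g)\leq|g|$ and $\nu_2(g^j)\leq j\,\nu_2(g)$.
\end{lemma}
\begin{proof}
If $2^e$ is the largest power of $2$ dividing an integer $k\neq0$, then modulo~$2$ the series $(1+Z)^k$ is $1+Z^{2^e}$ plus higher powers of $Z$. This proves the last inequality, because the series over $\FF_2$ have no zero divisors. Now write $g=a_1^{k_1}\cdots a_s^{k_s}$ with $a_i\neq a_{i+1}$ and $k_i\neq0$, and let $2^{e_i}$ be the largest power of $2$ dividing $k_i$. The coefficient of the word $a_1^{2^{e_1}}\cdots a_s^{2^{e_s}}$ is $\prod_i\binom{k_i}{2^{e_i}}$, which is odd, and this word has length at most $|g|$.
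\end{proof}

We consider functions on $F$ with values in $\RR$ or in $\FF_2$. Such a function has \emph{degree at most $d$}, where $d\geq0$ is real, if it is a linear combination of the functions $\binom gu$ with $|u|\leq d$. By Lemma~\ref{lem:cfl}, the degree of a product is at most the sum of the degrees. Two elements $g,h$ are \emph{separated in degree $d$} if some function of degree at most $d$ takes different values at them. This is equivalent to $\nu(g^{-1}h)\leq d$ over $\RR$, and to $\nu_2(g^{-1}h)\leq d$ over $\FF_2$.

\begin{lemma}\label{lem:translate}
If $f$ has degree at most $d$ and $h\in F$, then the functions $g\mapsto f(gh)$ and $g\mapsto f(g^{-1}hg)$ have degree at most $d$.
\end{lemma}
\begin{proof}
The first claim follows from $\binom{gh}u=\sum_{u=u'u''}\binom g{u'}\binom h{u''}$. The expansion of $g^{-1}$ is the image of the expansion of $g$ under the anti-automorphism $X_a\mapsto(1+X_a)^{-1}-1$, which does not lower degrees. Hence $g\mapsto\binom{g^{-1}}u$ has degree at most $|u|$. The second claim now follows by expanding $\binom{g^{-1}hg}u$ and using Lemma~\ref{lem:cfl}(iii).
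\end{proof}

The Cayley graph of $F$ is a tree. For $g\in F$ and $a\in\calA$ it has an edge $(g,a)$ with \emph{letter} $a$, \emph{tail} $g$, and \emph{head} $ga$. An \emph{edge function of degree at most $d$} is a function $\omega$ on the edges such that $g\mapsto\omega(g,a)$ has degree at most $d$ for every $a$. If $f$ is a function on $F$, we write $\bar f(g,a)=f(g)+f(ga)$; this is an edge function whose degree is at most that of $f$. The \emph{integral} $\int_g^h\omega$ is the sum of the values of $\omega$ along the path from $g$ to $h$, where an edge traversed from head to tail is counted with a minus sign.

\begin{lemma}\label{lem:integral}
If $\omega$ has degree at most $d$ and $g_0\in F$, then $g\mapsto\int_{g_0}^g\omega$ has degree at most $d+1$.
\end{lemma}
\begin{proof}
By linearity we may assume that $\omega(g,a)=\binom gu$ for one letter $a$ and that $\omega$ vanishes on the edges with other letters. Then the integral is $\binom g{ua}-\binom{g_0}{ua}$.
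\end{proof}

A finite set of vertices is \emph{$d$-free} if every function on it is the restriction of a function of degree at most $d$. This is a condition on the rank of an integer matrix, so a set that is $d$-free over $\FF_2$ is $d$-free over $\RR$.

\begin{lemma}\label{lem:ball}
The set $B_r=\{g\in F:|g|\leq r\}$ is $2r$-free.
\end{lemma}
\begin{proof}
Let $T$ be a finite subtree such that the tails of all its edges, or the heads of all its edges, lie in a $d$-free set. Then every function on the edges of $T$ is the restriction of an edge function of degree at most $d$. Integrating, we see that $T$ is $(d+1)$-free.

Suppose that $B_r$ is $2r$-free, which is clear for $r=0$. Let $B'$ consist of $B_r$ and the words of length $r+1$ that end in $\calA^{-1}$. The edges of $B'$ have their heads in $B_r$, and the edges of $B_{r+1}$ have their tails in $B'$. Hence $B_{r+1}$ is $(2r+2)$-free.
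\end{proof}

The \emph{path} of a reduced word $w$ is the path from $1$ to $w$; its edges correspond to the positions of $w$. An \emph{interval} is a nonempty set of consecutive edges of this path, and its \emph{label} is the corresponding factor of $w$. Let $K\geq2$ and $\lambda\geq1$ be integers. An interval $J$ is a \emph{$(K,\lambda)$-run} if its label has least period $q$ with $\#J\geq\max(Kq,\lambda)$, and no larger interval containing $J$ has period $q$.

\section{Depth of words without high powers}\label{sec:two}

In this section all functions take values in $\FF_2$, and $\theta=0.995$. A \emph{cyclic factor} of a cyclically reduced word $z$ is an occurrence of a nonempty factor of length at most $|z|$ in the cycle obtained by joining the two ends of $z$.

\begin{lemma}\label{lem:gain}
Let $z$ be a nonempty cyclically reduced word that is not a proper power. Give each position of $z$ a positive weight, let $\mu(y)$ be the total weight of a cyclic factor $y$, and let $M$ be the total weight of $z$. Suppose that the following hold for some $C\geq1$.
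\begin{enumerate}
\item[(a)] Every cyclic factor $y$ satisfies $\nu_2(y)\leq\mu(y)+C$, and any two cyclic factors $y,y'$ that differ as words satisfy $\nu_2(y^{-1}y')\leq\mu(y)+\mu(y')+2C$.
\item[(b)] There are numbers $\Delta_4,\Delta_5,\ldots\geq0$ with sum at most $0.127M+C$ such that, whenever the cycle is cut into at least $2^i$ cyclic factors with $i\geq4$, one of them satisfies $\nu_2(y)\leq\Delta_i$.
\end{enumerate}
Then $\nu_2(z)\leq\theta M+20000\,C$.
\end{lemma}
\begin{proof}
If $M\leq10^4C$, the claim follows from (a). Assume therefore that $C<10^{-4}M$ and, contrary to the claim, that $\nu_2(z)>\theta M$.

Fix a letter $a$ such that $a$ or $a^{-1}$ occurs in $z$, and let $E$ be a set of at least two edges with letter $a$ on the path of $z$. Since $z$ is cyclically reduced, their tails are distinct vertices of the cycle. They cut it into $\#E$ cyclic factors, the \emph{gaps} of $E$. Let $d(E)$ be the least value of $\nu_2$ on a gap. By (a),
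\begin{equation}\label{eq:gap}
d(E)\leq M/\#E+C<\nu_2(z).
\end{equation}
Some function of degree at most $d(E)$ is nonconstant on the tails. This is immediate unless the minimum is attained only by the gap $g^{-1}zg'$ leading from the last tail $g$ to the first tail $g'$. In that case $g$ and $zg'$ are separated in degree $d(E)$, while $zg'$ and $g'$ are not, by~\eqref{eq:gap}.

\emph{The halving procedure.} Start with the set $E$ of all edges with letter $a$ on the path. While $\#E\geq2$, choose a function $f$ of degree at most $d(E)$ that is nonconstant on the tails, split $E$ according to the value of $f$, and keep the smaller part. If the parts have equal size, either one may be kept. Number the resulting sets backwards as $E_0\subset E_1\subset\cdots$, so that $\#E_0=1$ and $\#E_{i+1}\geq2\,\#E_i$.

On the path of $z$, the indicator of the first set is an edge function of degree $0$, and each step multiplies it by $f$ or $1+f$. The indicator of $E_0$ has integral $1$. By Lemma~\ref{lem:integral},
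\[
\nu_2(z)\leq1+\sum_{i\geq1}d(E_i).
\]
By (b), the terms with $i\geq4$ contribute at most $0.127M+C$. Hence the terms with $i\leq3$ contribute at least $0.867M$. If there were fewer than three steps, or if $\#E_3\geq9$, then by~\eqref{eq:gap} they would contribute at most $(\frac12+\frac14+\frac19)M+3C<0.862M$. Consequently $\#E_3=8$, $\#E_2=4$, and $\#E_1=2$. Using~\eqref{eq:gap} once more, we get
\begin{equation}\label{eq:tight}
d(E_3)\geq0.116M\qquad\text{and}\qquad d(E_1)\geq0.491M.
\end{equation}

These conclusions hold however the procedure is carried out. Fix the steps up to a set $E_3$ of eight edges. It is split into two sets of four, either of which may be kept, and each of these is split into two pairs, either of which may be kept. Thus $E_3$ is the union of four disjoint pairs $P$, each with $d(P)\geq0.491M$.

\emph{The word is a square.} Let $y_1,\ldots,y_8$ be the gaps of $E_3$ in cyclic order, with indices taken modulo~$8$. By (a) and~\eqref{eq:tight}, each has weight at least $0.115M$. A product of at most three consecutive gaps therefore has weight at most $0.425M$, and by (a) it cannot be a gap of one of the pairs. It follows that every pair consists of two opposite edges of $E_3$. Hence the words $s_k=y_ky_{k+1}y_{k+2}y_{k+3}$ satisfy $\nu_2(s_k)\geq0.491M$ for all $k$. The identity
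\[
y_k^{-1}y_{k+4}=(y_k^{-1}s_k^{-1}y_k)\,s_{k+1}
\]
shows that $\nu_2(y_k^{-1}y_{k+4})\geq0.491M$. On the other hand, $\mu(y_k)+\mu(y_{k+4})\leq0.31M$, so (a) forces $y_k=y_{k+4}$. Thus $z$ is conjugate to $s_1^2$, a contradiction.
\end{proof}

We now iterate Lemma~\ref{lem:gain}. Its hypotheses involve words that are not factors of the original word, so the induction is carried out for products of factors.

\begin{lemma}\label{lem:iterate}
Let $w$ be a reduced word, let $U$ be the union of its $(K,\lambda)$-runs, and put $C_m=\lambda(10^5K)^m$. Suppose that $g\neq1$ is a product $v_1\cdots v_t$, where $v_i$ is the label of an interval $J_i$ or the inverse of that label. Then for every integer $m\geq0$,
\begin{equation}\label{eq:iterate}
\nu_2(g)\leq\sum_{i=1}^t\bigl(\theta^m\,\#J_i+2\,\#(J_i\cap U)+C_m\bigr).
\end{equation}
\end{lemma}
\begin{proof}
The case $m=0$ follows from Lemma~\ref{lem:linear}. Assume that the claim holds for $0,\ldots,m$; we prove it for $m+1$.

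Free and cyclic reduction only shorten or delete some of the $v_i$, and they do not change $\nu_2(g)$. We may thus assume that the concatenation $v_1\cdots v_t$ is cyclically reduced. Call a position of $g$ \emph{marked} if it comes from an edge of $U$, and let $h$ be the number of marked positions. Write $g=z^j$, where $z$ is not a proper power. We must show that
\begin{equation}\label{eq:goal}
\nu_2(g)\leq\theta^{m+1}|g|+2h+tC_{m+1}.
\end{equation}

\emph{Case (i)}. Suppose that $j>2tK$. Every $v_i$ has period $|z|$. If $|v_i|\geq\max(K|z|,\lambda)$, then $J_i$ lies in a $(K,\lambda)$-run, and all positions of $v_i$ are marked. Therefore
\[
|g|-h\leq t(K|z|+\lambda)\leq|g|/2+t\lambda.
\]
By Lemma~\ref{lem:linear} we get $\nu_2(g)\leq|g|\leq2h+2t\lambda$, which implies~\eqref{eq:goal}.

\emph{Case (ii)}. Suppose that $j\leq2tK$. Call a position of $g$ \emph{initial} if it begins one of the $v_i$ or one of the $j$ copies of $z$. Give every position the weight $\theta^m$, plus $2$ if it is marked, plus $C_m$ if it is initial. Choose a copy of $z$ of least weight $M$, so that
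\[
jM\leq\theta^m|g|+2h+(t+j)C_m.
\]
We verify the hypotheses of Lemma~\ref{lem:gain} for this copy with $C=C_m$.

Cut a cyclic factor $y$ before each of its initial positions. Every part is the label of an interval or the inverse of one, and every part except possibly the first contains an initial position. Hence (a) follows from~\eqref{eq:iterate}, applied to $y$ and to $y^{-1}y'$. In the same way,~\eqref{eq:iterate} with $m-p$ in place of $m$ gives
\[
\nu_2(y)\leq\theta^{-p}\mu(y)+C_{m-p}\qquad(1\leq p<m).
\]
For $p\geq m$ we have $\nu_2(y)\leq|y|\leq\theta^{-p}\mu(y)$. If the cycle is cut into at least $2^{p+3}$ cyclic factors, one of them has weight at most $2^{-p-3}M$. For $p\geq1$ we may therefore take $\Delta_{p+3}=\theta^{-p}2^{-p-3}M$, increased by $C_{m-p}$ when $p<m$. The sum of these numbers is at most
\[
\frac{M}{8(2\theta-1)}+C_m\leq0.127M+C_m,
\]
which proves (b).

Lemmas~\ref{lem:linear} and~\ref{lem:gain} now yield
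\[
\nu_2(g)\leq j(\theta M+20000\,C_m)\leq\theta^{m+1}|g|+2h+(t+20001j)C_m.
\]
Since $t+20001j\leq10^5Kt$, this implies~\eqref{eq:goal}.
\end{proof}

\begin{theorem}\label{thm:powerfree}
Let $K\geq2$ be an integer and put $\delta=1/(5000\log_2K)$. If a reduced word $w\neq1$ has no nonempty factor of the form $u^K$, then
\[
\nu(w)\leq\nu_2(w)\leq3|w|^{1-\delta}.
\]
In particular, if $w\in\gamma_n$, then $|w|\geq(n/3)^{1+\delta}$.
\end{theorem}
\begin{proof}
Put $L=|w|$. The word $w$ has no $(K,1)$-runs, so Lemma~\ref{lem:iterate} gives $\nu_2(w)\leq\theta^mL+(10^5K)^m$ for every $m$. Take $m=\lfloor\log L/(2\log(10^5K))\rfloor$. The second term is then at most $L^{1/2}$. Since $\log_2(10^5K)\leq18\log_2K$ and $\log_2(1/\theta)>36/5000$, the first term is at most $\theta^{-1}L^{1-\delta}$.
\end{proof}

\begin{remark}
Some restriction on powers is needed modulo~$2$, because $\nu_2(a^{2^e})=2^e$. Excluding only proper powers would not be enough either: the commutator of $a^{2^e}$ and $b^{2^e}$ has length $2^{e+2}$ and satisfies $\nu_2=2^{e+1}$.
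\end{remark}

\section{Depth of arbitrary words}

In this section we remove the restriction on powers by passing to real-valued functions. Fix a reduced word $w\neq1$. For an edge $e$ of its path, let $\varepsilon(e)=1$ if the path traverses $e$ from tail to head, and let $\varepsilon(e)=-1$ otherwise. We say that an interval $J$ has \emph{cost at most $c$}, where $c\geq1$, if the following two conditions hold over $\RR$.
\begin{enumerate}
\item[(C1)] For every $e\in J$ there is an edge function $\eta$ of degree at most $c$ such that $\varepsilon\eta$ is nonnegative on $J$ and positive at $e$.
\item[(C2)] For each of the at most two vertices of the path immediately before and after $J$, there is a function of degree at most $c$ that vanishes at all vertices of $J$ but not at that vertex.
\end{enumerate}

\begin{lemma}\label{lem:glue}
If the edges of the path of $w$ are covered by intervals $J_1,\ldots,J_s$ of cost at most $c_1,\ldots,c_s$, then $\nu(w)\leq10(c_1+\cdots+c_s)$.
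\end{lemma}
\begin{proof}
We may assume that the cover is minimal and is numbered from left to right. Let $I_i$ be the set of edges that come after $J_{i-1}$ and before $J_{i+1}$, where conditions involving $J_0$ or $J_{s+1}$ are void. By minimality, $I_i$ is a nonempty subinterval of $J_i$.

Let $i>1$, and let $e\in J_i$ be the first edge after $J_{i-1}$. Take $f$ from (C2) for $J_{i-1}$ and the vertex following it, and take $\eta$ from (C1) for $J_i$ and $e$. Let $G$ be the integral of $\bar f^{\,2}\eta$ from the last vertex of $J_{i-1}$. Then $G$ vanishes at the vertices of $J_{i-1}$ and is positive at all later vertices of $J_i$. Hence the edge function $P_i=\bar G$ vanishes on $J_{i-1}$ and is positive on $I_i$. Its degree is at most $2c_{i-1}+c_i+1$. Symmetrically, for $i<s$ there is an edge function $Q_i$ of degree at most $2c_{i+1}+c_i+1$ that vanishes on $J_{i+1}$ and is positive on $I_i$. Put $P_1=Q_s=1$.

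Take $\eta_i$ from (C1) for $J_i$ and an edge of $I_i$, and put $\omega_i=P_iQ_i\eta_i$. Then $\omega_i$ vanishes on $J_{i-1}\cup J_{i+1}$, and its integral over $I_i$ is positive. Define
\[
H_0=1,\qquad H_i(g)=\int_1^g\bar H_{i-1}\,\omega_i\quad(1\leq i\leq s).
\]
We claim that, along the path of $w$, the function $H_i$ vanishes up to the first vertex of $I_i$, and that it is a positive constant from the last vertex of $I_i$ to the last vertex of $J_{i+1}$. For $i=s$ the second statement means that $H_s(w)>0$.

We argue by induction on $i$. An edge before $I_i$ either belongs to $J_{i-1}$, where $\omega_i$ vanishes, or precedes $I_{i-1}$, where $\bar H_{i-1}$ vanishes. On $I_i$ the function $\bar H_{i-1}$ is a positive constant, so these edges make a positive contribution. They are followed by the edges of $J_{i+1}$, where $\omega_i$ vanishes. This proves the claim.

Thus $H_s$ separates $1$ from $w$. By Lemma~\ref{lem:integral}, its degree is at most $7(c_1+\cdots+c_s)+3s$, and the result follows.
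\end{proof}

The next lemma shows that the cost of a run does not depend on its exponent.

\begin{lemma}\label{lem:run}
A $(K,\lambda)$-run whose label has least period $q$ has cost at most $6q$.
\end{lemma}
\begin{proof}
Let $J$ be the run, let $g_0$ be its first vertex, and let $u$ be the prefix of length $q$ of its label. Since $K\geq2$ and $q$ is the least period, $u$ is cyclically reduced and is not a proper power. Put
\[
\rho(g)=g^{-1}(g_0ug_0^{-1})g.
\]
At every vertex of $J$, the value of $\rho$ is a cyclic rotation of $u$. By Lemmas~\ref{lem:translate} and~\ref{lem:ball}, every function of $\rho(g)$ agrees, on the set where $|\rho(g)|\leq q+2$, with a function of $g$ of degree at most $2q+4\leq6q$.

Let $g$ be the last vertex of $J$, and suppose that the path continues to $gx$ with $x\in\calA\cup\calA^{-1}$. The word $\rho(g)$ does not begin with $x$, by the maximality of $J$. It does not end with $x^{-1}$, because $w$ is reduced. Hence $\rho(gx)=x^{-1}\rho(g)x$ has length $q+2$ and is not a rotation of $u$. The vertex before $J$ is treated in the same way. This proves (C2).

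Let $e=(g,a)$ be an edge of $J$. If $\varepsilon(e)=1$, then $\rho(g)$ begins with $a$, and if $\varepsilon(e)=-1$, then $\rho(g)$ ends with $a^{-1}$. These possibilities exclude each other, since $\rho(g)$ is cyclically reduced. Thus all edges $(g',a)\in J$ with $\rho(g')=\rho(g)$ have the same sign as $e$. There is an edge function of degree at most $6q$ that equals $\varepsilon(e)$ on these edges and $0$ on the other edges of $J$. This proves (C1).
\end{proof}

For the remaining intervals we use the results of Section~\ref{sec:two}, through the following lemma.

\begin{lemma}\label{lem:free}
Let $J$ be an interval of $\ell$ edges, carrying positive weights with total $M$, and let $C\geq1$. Suppose that the label $y$ of every subinterval satisfies $\nu_2(y)\leq\mu(y)+C$, where $\mu(y)$ is the weight of the subinterval. Then the set of vertices of $J$ is $d$-free over $\RR$ for
\[
d=8M+C(1+3\log_2\ell).
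\]
\end{lemma}
\begin{proof}
It suffices to work over $\FF_2$ and to construct, for a given vertex $g$ of $J$, a function of degree at most $d$ that equals $1$ at $g$ and $0$ at the other vertices.

Let $Z$ be a set of $N\geq1$ vertices of $J$ other than $g$, and put $d'=2M/N+C$. Suppose that $r$ elements of $Z$ are not separated from $g$ in degree $d'$. Together with $g$, they bound $r$ disjoint subintervals whose labels satisfy $\nu_2(y)>d'$. Each of these has weight greater than $2M/N$, so $r<N/2$.

Choose $f$ uniformly at random among the functions of degree at most $d'$ with $f(g)=1$. It vanishes with probability $1/2$ at each vertex that is separated from $g$. Hence some such $f$ vanishes at no fewer than $N/4$ elements of $Z$.

Start with the set $Z$ of all $\ell$ vertices other than $g$, remove the zeros of $f$, and repeat until $Z$ is empty. The size of $Z$ is multiplied by at most $3/4$ at every step. There are therefore at most $1+3\log_2\ell$ steps, and the sum of the numbers $1/N$ over all steps is at most $4$. The product of the chosen functions has the required properties.
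\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $A$ such that every element $w\in F$ of length $L\geq16$ satisfies
\[
\nu(w)\leq A\,\frac{L(\log\log L)^2}{\log L}.
\]
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:linear} we may assume that $L$ is large. Let $K=\lceil\log_2L\rceil$, let $m$ be the least integer with $\theta^m\leq1/K$, and put
\[
B=(10^5K)^m,\qquad\Lambda=BK^2,\qquad r=\lfloor\log L/\log\Lambda\rfloor.
\]
Then $m=O(\log\log L)$ and $\log\Lambda=O((\log\log L)^2)$. In particular $1\leq r\leq K$, and it suffices to prove that $\nu(w)=O(L/r)$.

Let $U_i$ be the union of the $(K,\Lambda^i)$-runs of $w$. Since $U_0\supseteq U_1\supseteq\cdots\supseteq U_r$, there is an index $i<r$ such that
\[
\#(U_i\setminus U_{i+1})\leq L/r.
\]
We cover the path of $w$ by intervals of two kinds.

First, take a minimal family of $(K,\Lambda^{i+1})$-runs covering $U_{i+1}$. No edge lies in three of them, so their lengths sum to at most $2L$. By Lemma~\ref{lem:run}, such a run $J$ has cost at most $6\,\#J/K$. Their total cost is thus at most $12L/K$.

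Second, take the maximal intervals disjoint from $U_{i+1}$. Two consecutive ones are at least $\Lambda^{i+1}$ edges apart, and $\Lambda^{i+1}\leq L$, so there are at most $2L/\Lambda^{i+1}$ of them. Let $J$ be one of them, and let $J^+$ be obtained by adding the adjacent edges of the path. Give each edge the weight $\theta^m$, plus $2$ if it lies in $U_i$. By Lemma~\ref{lem:iterate} with $\lambda=\Lambda^i$ and $t=1$, the interval $J^+$ satisfies the hypothesis of Lemma~\ref{lem:free} with $C=\Lambda^iB$. Its vertices are therefore $d$-free for
\[
d=8\bigl(\#J/K+2\,\#(J\cap U_i)+6\bigr)+4K\Lambda^iB.
\]
This implies (C1) and (C2), so $J$ has cost at most $d$. As $J\cap U_i\subseteq U_i\setminus U_{i+1}$, the total cost of the intervals of the second kind is at most
\[
\frac{8L}{K}+\frac{16L}{r}+\frac{2L}{\Lambda^{i+1}}\bigl(48+4K\Lambda^iB\bigr)=O(L/r).
\]
Lemma~\ref{lem:glue} now gives $\nu(w)=O(L/r)$.
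\end{proof}

\begin{corollary}\label{cor:girth}
There is an absolute constant $c>0$ such that, for all sufficiently large $n$,
\[
\alpha(n)\geq c\,\frac{n\log n}{(\log\log n)^2}.
\]
In particular, $\alpha(n)/n$ tends to infinity.
\end{corollary}
\begin{proof}
Let $w\in\gamma_n$ be nontrivial and of length $L$. Then $n\leq\nu(w)\leq L$ by Lemmas~\ref{lem:cfl} and~\ref{lem:linear}. The claim follows from Theorem~\ref{thm:main}, because $\log x/(\log\log x)^2$ is increasing for large $x$.
\end{proof}

\begin{corollary}\label{cor:lyndon}
If $g$ and $h$ are distinct reduced words of length at most $L$, where $L\geq16$, then $\binom gu\neq\binom hu$ for some Lyndon word $u$ of length $O(L(\log\log L)^2/\log L)$.
\end{corollary}
\begin{proof}
For $|u|=\nu(g^{-1}h)$ we have $\binom hu-\binom gu=\binom{g^{-1}h}u$. Apply Lemma~\ref{lem:cfl}(ii) and Theorem~\ref{thm:main} to $g^{-1}h$.
\end{proof}

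\begin{remark}
The saving in Theorem~\ref{thm:main} is only logarithmic because of the choice of the index $i$. Runs shorter than $\Lambda^i$ are absorbed by the argument modulo~$2$, and runs longer than $\Lambda^{i+1}$ are handled over $\RR$, but the runs in between are charged their full length. We do not know how to do better for a word in which runs of all sizes occupy equal shares of the length. Theorem~\ref{thm:powerfree} suggests that this is a limitation of the method.
\end{remark}

\begin{conjecture}
There is a constant $\delta>0$ such that $\alpha(n)\geq n^{1+\delta}$ for all $n$.
\end{conjecture}

By Elkasapy's construction~\cite{Elkasapy}, any such $\delta$ satisfies $1+\delta\leq\log_\phi2$.

\end{document}
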